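# Uniqueness and shape stability for the Coulomb friction law in a 2D linear elastic model

Claude

*Autonomous unpublished manuscript*

**Abstract.** This work deals with the static unilateral contact of a plane linearly elastic body with a rigid foundation, under the local Coulomb friction law. We prove that there is exactly one finite-energy solution when the friction coefficient lies below a positive threshold. The threshold depends only on the body: nothing is assumed on the size of the loads or on the contact, stick and slip zones. The material may be anisotropic and heterogeneous. The body is assumed smooth near the potential contact zone, which is kept away from the clamped part. In this setting the result answers the long-standing question of uniqueness for small friction. The solution is also Lipschitz continuous with respect to the loads, the friction coefficient and the shape, and it has a material derivative at almost every shape of a finite-dimensional family. The proof rests on a weighted energy inequality, whose weight comes from a holomorphic function built on the difference of two solutions.

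**Keywords:** Contact mechanics, Coulomb's friction law, Signorini's unilateral conditions, uniqueness, shape sensitivity analysis, conjugate harmonic functions.

**AMS Classification:** 74M10, 74M15, 74G30, 49J40, 49Q12, 42A50.

## 1 Introduction

Shape sensitivity analysis in frictional contact has been developed mostly for the Tresca law, by dualization [20], by penalization [8] and by twice epi-differentiability, as in the work of Bourdin, Caubet and Jacob de Cordemoy [7] on plane elasticity. The Tresca law prescribes the friction threshold. It is a convex substitute for the Coulomb law, in which the threshold is proportional to the unknown contact pressure. For the Coulomb law itself, shape sensitivity is understood after discretization (see [6]). At the continuous level a more basic question comes first: do the shape and the loads determine the displacement?

The problem was formulated by Duvaut and Lions in 1972 [9]. Solutions exist for small friction coefficients [18, 15, 10], and for all coefficients in plane isotropic elasticity [3]. Several solutions may coexist when the coefficient is large [14]. For small coefficients, only partial uniqueness results are available. The closest one is Renard's criterion [19], which requires the coefficient to be small in terms of a multiplier norm of the slip direction of a solution. No bound on that norm in terms of the data is provided. The classical uniqueness threshold for finite element approximations tends to zero with the mesh size [13]. Uniqueness is also known for some steady sliding problems, where the slip direction is prescribed (see [2] and references therein). Ballard and Iurlano [4] recorded in 2025 that repeated attempts had produced neither a proof of uniqueness for small friction nor a counterexample. The present paper gives a proof in two dimensions.

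**Description of the contact problem.** Precise assumptions are given in Section 2.1. Let $\Omega\subset\mathbb R^2$ be an elastic body with boundary $\Gamma=\Gamma_{\rm D}\cup\Gamma_{\rm N}\cup\Gamma_{\rm C}$. We consider

$$
\left\{\begin{array}{ll}
-\operatorname{div}(\mathrm{Ae}(u))=f&\text{in }\Omega,\\
u=0&\text{on }\Gamma_{\rm D},\\
\mathrm{Ae}(u)\mathrm n=\ell&\text{on }\Gamma_{\rm N},\\
u_{\rm n}\le g_{\rm n},\quad\sigma_{\rm n}\le0,\quad(u_{\rm n}-g_{\rm n})\sigma_{\rm n}=0&\text{on }\Gamma_{\rm C},\\
|\sigma_\tau|\le\mathcal F|\sigma_{\rm n}|,\quad(u_\tau-g_\tau)\sigma_\tau+\mathcal F|u_\tau-g_\tau|\,|\sigma_{\rm n}|=0&\text{on }\Gamma_{\rm C}.
\end{array}\right.\tag{CP}
$$

Here $\sigma_{\rm n}$ and $\sigma_\tau$ are the normal and shear stresses, $g_{\rm n}$ is the initial gap and $\mathcal F\ge0$ is the friction coefficient. The choice $g_\tau=0$ gives the static problem. Taking for $g_\tau$ the previous tangential displacement gives one time step of the quasistatic problem.

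**The classical energy argument and its obstruction.** If $u_1,u_2$ solve (CP), then $u=u_1-u_2$ satisfies

$$
\int_\Omega\mathrm{Ae}(u):\mathrm e(u)\le\int_{\Gamma_{\rm C}}\mathcal F\,\sigma_{\rm n}(u)\big(|u_{1\tau}-g_\tau|-|u_{2\tau}-g_\tau|\big).
$$

The energy controls $\sigma_{\rm n}(u)$ only in $H^{-1/2}$, and the absolute value is not a Lipschitz map of $H^{1/2}$. So these bounds do not allow the right-hand side to be absorbed, however small $\mathcal F$ is.

**Overcoming the obstruction with a holomorphic weight.** Denote by $h,s,p,q$ the differences of the gaps, slips, pressures and shear stresses of two solutions. The contact conditions give

$$
ph\le0,\qquad qs\le\mathcal F|p||s|.
$$

For an isotropic half-plane, in suitable units, elasticity gives $p=\Lambda h-\beta s'$ and $q=\Lambda s+\beta h'$, where $\Lambda$ is the half-Laplacian and $|\beta|<1$.

We first tilt the test field $(h,s)$ into $(h+\alpha s,s)$, where $\alpha$ is roughly $2\|\mathcal F\|_\infty\operatorname{sgn}(hs)$. The work of $(p,q)$ is then nonpositive, at the cost of two new terms. The first, $\int\alpha s\Lambda h$, can be bounded from below. The second, $-\beta\int\alpha ss'$, is a transport term of critical order with a merely bounded coefficient, and it cannot be absorbed. We cancel it by testing instead with

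$$
(wh+\psi s,\ ws),\qquad\text{where}\quad w-i\beta\psi=\exp\big(-i\beta(\alpha+i\tilde\alpha)\big)
$$

and $\tilde\alpha$ is the conjugate function of $\alpha$. The cancellation comes from the Cauchy–Riemann equations. The weight $w$ may be unbounded and may approach zero, but it is close to $1$ in Lebesgue norms, which is enough.

**Main results.** Fix $\delta\in(0,\frac14]$. There is a threshold $\mathcal F_\delta>0$, depending only on $\delta$ and on the body (or the family of bodies), such that the following holds when $\|\mathcal F\|_\infty\le\mathcal F_\delta$.

1. For all data, (CP) has exactly one weak solution in $H^1(\Omega,\mathbb R^2)$, and its contact stresses belong to $L^{3/2}(\Gamma_{\rm C})$ (Theorem 2.10).
2. As an element of $H^{1-\delta}(\Omega,\mathbb R^2)$, the solution is a globally Lipschitz function of $(f,\ell,g)$ and a Lipschitz function of $\mathcal F$. It is locally Hölder continuous in the energy norm (Theorem 2.10).
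3. The same holds with respect to the shape, in compact finite-dimensional families (Theorem 2.11). At almost every shape the material derivative exists and satisfies the linearized contact conditions (Corollary 2.12).

**Scope and additional comments.** The threshold is obtained by compactness and is not explicit. The contact zone may not reach a corner or the clamped part. The proof is specific to dimension two. It concerns static and incremental problems, and not the evolution in continuous time, for which uniqueness can fail at small friction even with finitely many degrees of freedom [1].

**Remark 1.1.** Several ingredients have classical origins. The Hilbert transform structure of the elastic Neumann-to-Dirichlet map was exploited for Coulomb friction in [5, 2, 3], and $L^p$ bounds on the pressure for steady sliding appear in [2]. Exponentials of conjugate functions are the canonical solutions of Carleman's equation (see [21, 2]). Weighting by a positive solution of an adjoint equation is the usual ground state transform. Step 3 of Lemma 2.7 is a variant of Kato's inequality [16], and Step 3 of Lemma 2.4 follows Calderón's proof of the M. Riesz theorem. Existence is not the new point, but a short proof is included to cover our class of data.

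**Organization of the paper.** All results are stated and proved in Section 2. Appendices A and B collect the classical facts that are used without proof.

## 2 Main results

Section 2.1 fixes the setting, and Section 2.2 reduces (CP) to the boundary. Section 2.3 shows that all weak solutions have contact stresses in $L^{3/2}$. The central weighted inequality is proved in Section 2.4. Uniqueness follows in Section 2.5, and dependence on the shape in Section 2.6.

### 2.1 Notation, assumptions and weak solutions

We call $(\Omega,\mathrm A,\Gamma_{\rm D},\Gamma_{\rm C})$ *the body* and make the following assumptions.

- **(A1)** $\Omega\subset\mathbb R^2$ is bounded, open and connected. Its boundary $\Gamma$ is Lipschitz and is the disjoint union of $\Gamma_{\rm D}$, $\Gamma_{\rm N}$ and $\Gamma_{\rm C}$. The set $\Gamma_{\rm D}$ is closed and has positive length. The set $\Gamma_{\rm C}$ is a finite disjoint union of closed arcs of positive length and of components of $\Gamma$.
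- **(A2)** The stiffness tensor $\mathrm A$ is bounded and measurable, has the usual symmetries, and is uniformly positive definite on symmetric matrices.
- **(A3)** There is a relatively open set $\Gamma_0$ of class $C^\infty$ with $\Gamma_{\rm C}\subset\Gamma_0\subset\Gamma\setminus\Gamma_{\rm D}$. Near $\Gamma_0$, the tensor $\mathrm A$ is $C^\infty$ up to the boundary.

Let $\mathrm n$ be the outward unit normal and $\tau$ a unit tangent. We write $v_{\rm n}=v\cdot\mathrm n$, $v_\tau=v\cdot\tau$ and $\mathrm e(v)=(\nabla v+\nabla v^\top)/2$. By Korn's inequality, the form $a(u,v)=\int_\Omega\mathrm{Ae}(u):\mathrm e(v)$ is coercive on

$$
H^1_{\rm D}=\{v\in H^1(\Omega,\mathbb R^2)\mid v=0\text{ on }\Gamma_{\rm D}\}.
$$

Throughout, $r=3/2$ and $\delta\in(0,\frac14]$ are fixed. The constants $c,C>0$ depend only on the body and on $\delta$. The data are

$$
\mathsf d=(f,\ell,g)\in\mathcal D:=L^2(\Omega,\mathbb R^2)\times L^2(\Gamma_{\rm N},\mathbb R^2)\times W^{1,r}(\Gamma_{\rm C},\mathbb R^2),\qquad g=(g_{\rm n},g_\tau),
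$$

and a bounded Borel function $\mathcal F:\Gamma_{\rm C}\to[0,\infty)$, whose supremum is $\|\mathcal F\|_\infty$.

Let $\nu\in H^{-1/2}(\Gamma)$ be a nonnegative measure. For Lipschitz $v$ we have $\int|v|\,d\nu\le C\|\nu\|_{H^{-1/2}}\|v\|_{H^{1/2}}$. By density, every $v\in H^{1/2}(\Gamma)$ defines an element of $L^1(\nu)$. Moreover, every measure dominated by $\nu$ belongs to $H^{-1/2}(\Gamma)$.

**Definition 2.1.** A field $u\in H^1_{\rm D}$ is a *weak solution* to (CP) if there are measures $\sigma_{\rm n},\sigma_\tau\in H^{-1/2}(\Gamma)$, supported in $\Gamma_{\rm C}$, such that

$$
a(u,v)=\int_\Omega f\cdot v+\int_{\Gamma_{\rm N}}\ell\cdot v+\int v_{\rm n}\,d\sigma_{\rm n}+\int v_\tau\,d\sigma_\tau\qquad\forall v\in H^1_{\rm D},
$$

$u_{\rm n}\le g_{\rm n}$ a.e. on $\Gamma_{\rm C}$, and the four other contact conditions of (CP) hold between measures.

**Remark 2.2.** For Lipschitz $\mathcal F$, this is the usual multiplier form of the quasi-variational inequality of [9] (see [19]). Requiring measures is no restriction: a nonpositive distribution is a measure, and the friction bound then makes $\sigma_\tau$ a measure as well.

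### 2.2 Reduction to the boundary

We parametrize each component of $\Gamma$ by $x\in\mathbb R/2\pi\mathbb Z$, proportionally to arclength. This identifies $\Gamma$ with a finite disjoint union $\Sigma$ of unit circles, which bounds a disjoint union $\mathbb D$ of unit discs. Functions on $\Sigma$ are identified with measures through $dx$, and a prime denotes $d/dx$. The operators $\mathcal H$, $\Lambda$ and $\Lambda^{-1}$ of Appendix A act on each circle. Fix $\chi\in C_c^\infty(\Gamma_0)$ equal to $1$ near $\Gamma_{\rm C}$.

**Lemma 2.3 (The Neumann-to-Dirichlet map).** *There are smooth functions $c_1,c_2>0$ and $\kappa=m+i\beta$ on $\Sigma$, with $\lambda:=1-|\kappa|^2>0$, for which the following holds. Put $Rv=(-c_1v_{\rm n},c_2v_\tau)$. For $T=(p,q)\in H^{-1/2}(\Sigma,\mathbb R^2)$, define $\mathcal ST\in H^1_{\rm D}$ by*

$$
a(\mathcal ST,v)=\langle T,\chi Rv\rangle\qquad\forall v\in H^1_{\rm D},
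$$

*and set*

$$
\mathcal GT=\Lambda^{-1}\left(\frac{p-mq}{\lambda}-\mathcal H\Big(\frac{\beta q}{\lambda}\Big),\ \frac{q-mp}{\lambda}+\mathcal H\Big(\frac{\beta p}{\lambda}\Big)\right).\tag{2.1}
$$

*Then $\mathcal K:=\chi R\mathcal S-\chi\mathcal G\chi$ extends to a bounded operator from $H^{-1}(\Sigma)$ to $H^1(\Sigma)$, and*

$$
\|\mathcal ST\|_{H^{1-t}(\Omega)}\le C\|T\|_{H^{-1/2-t}}\qquad(0\le t\le1).\tag{2.2}
$$

*Proof. Step 1: frozen coefficients.* Near $\Gamma_0$ we use coordinates $(x,y)$, where $y\ge0$ is the distance to $\Gamma_0$, and we keep Cartesian components for vectors. The energy density becomes $\sum_{j,l}a^{jl}(x,y)\partial_lu\cdot\partial_jv\,dx\,dy$, with smooth matrices $a^{jl}$. With $D_1=i$ and $D_2=d/dy$, consider the Hermitian form

$$
b_x(\phi_1,\phi_2)=\int_0^\infty\sum_{j,l}a^{jl}(x,0)D_l\phi_1\cdot\overline{D_j\phi_2}\,dy .
$$

Up to a positive factor, this is the energy per period of one nonzero Fourier mode in a homogeneous elastic half-plane. By Korn's inequality it is coercive on $H^1(\mathbb R_+,\mathbb C^2)$. Hence there is a unique matrix function $E(x,y)$ such that $b_x(E(x,\cdot)v,\phi)=v\cdot\overline{\phi(0)}$ for all $v\in\mathbb C^2$ and all $\phi$.

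This function solves $\sum a^{jl}(x,0)D_jD_lE=0$, a system with no purely imaginary characteristic root. So $E$ is smooth and decays exponentially in $y$ with all its derivatives, locally uniformly in $x$. The matrix $E(x,0)$ is Hermitian and positive definite.

Near $\operatorname{supp}\chi$, define $c_1,c_2,\kappa$ by writing $E(x,0)^{-1}$ in the frame $(-\mathrm n,\tau)$ as

$$
\begin{pmatrix}c_1^2&c_1c_2\bar\kappa\\c_1c_2\kappa&c_2^2\end{pmatrix}.
$$

Extend them to $\Sigma$ by joining this matrix to the identity with a fixed cut-off. Then $|\kappa|<1$, and on $\operatorname{supp}\chi$

$$
RE(x,0)R^\top=\mathsf G:=\frac1\lambda\begin{pmatrix}1&-\bar\kappa\\-\kappa&1\end{pmatrix}.
$$

*Step 2: an approximate solution.* Let $T$ be smooth and put $\mathsf t=\chi R^\top T$. Take a cut-off $\chi_1(x,y)$ supported in the coordinate region and equal to $1$ near $\operatorname{supp}\chi\times\{0\}$. Over each circle, set

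$$
u^\sharp=2\chi_1\operatorname{Re}\sum_{\xi\ge1}\xi^{-1}e^{i\xi x}E(x,\xi y)\,\hat{\mathsf t}(\xi).
$$

If $E_1(x,y)$ is smooth, periodic in $x$, and exponentially decaying in $y$ with its derivatives, then

$$
\Big\|\sum_{\xi\ge1}e^{i\xi x}E_1(x,\xi y)\hat{\mathsf t}(\xi)\Big\|_{L^2(dx\,dy)}^2\le C\sum_{\xi\ge1}\frac{|\hat{\mathsf t}(\xi)|^2}{\xi}\le C\|T\|^2_{H^{-1/2}}.\tag{2.3}
$$

This follows by expanding $E_1$ in a Fourier series in $x$ and applying Parseval's identity to each term. In particular $\|u^\sharp\|_{H^1}\le C\|T\|_{H^{-1/2}}$.

Apply the elasticity operator to $u^\sharp$. By the equation for $E$, the only terms that keep a factor $\xi$ can be written with the coefficients $a^{jl}(x,y)-a^{jl}(x,0)=O(y)$. Absorbing $\xi y$ into $E_1$, we see from (2.3) that the body force of $u^\sharp$ is bounded in $L^2$ by $C\|T\|_{H^{-1/2}}$.

By the boundary condition for $E$, the traction of $u^\sharp$ is $\chi_1(\mathsf t-\hat{\mathsf t}(0))$ plus terms carrying a factor $\xi^{-1}$. It therefore differs from $\mathsf t$ by at most $C\|T\|_{H^{-1/2}}$ in $H^{1/2}$. Proposition B.1 gives

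$$
\|\chi R(\mathcal ST-u^\sharp)\|_{H^{3/2}(\Sigma)}\le C\|T\|_{H^{-1/2}}.
$$

*Step 3: conclusion.* Modulo operators of order $-2$, the operator $\mathcal G$ equals $(\operatorname{Re}\mathsf G-\operatorname{Im}\mathsf G\,\mathcal H)\Lambda^{-1}$ and is symmetric, and the map $T\mapsto\chi Ru^\sharp|_{y=0}$ equals $\chi\mathcal G\chi$. Thus $\mathcal K$ maps $H^{-1/2}$ to $H^{3/2}$. Since $\chi R\mathcal S$ is symmetric, the adjoint of $\mathcal K$ does so too. By duality $\mathcal K$ maps $H^{-3/2}$ to $H^{1/2}$, and by interpolation it maps $H^{-1}$ to $H^1$.

Estimate (2.2) is clear for $t=0$. If $v\in H^1_{\rm D}$ is the displacement produced by a body force $f\in L^2$ alone, then Proposition B.1 gives

$$
\int_\Omega f\cdot\mathcal ST=\langle T,\chi Rv\rangle\le C\|T\|_{H^{-3/2}}\|f\|_{L^2}.
$$

This is the case $t=1$. The others follow by interpolation. ∎

Put $\mathcal M=\mathcal G+\mathcal K$. It is bounded from $L^r$ to $W^{1,r}$, and from $H^{t-1}$ to $H^t$ for $0\le t\le1$. If $T\in H^{-1/2}$ is supported in $\Gamma_{\rm C}$, then $\mathcal MT=R\mathcal ST$ near $\Gamma_{\rm C}$. Since traces supported in $\operatorname{supp}\chi$ can be lifted to $H^1_{\rm D}$, such a $T$ satisfies

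$$
\langle T,\mathcal MT\rangle=a(\mathcal ST,\mathcal ST)\ge c\|T\|_{H^{-1/2}}^2.\tag{2.4}
$$

Let $u^0\in H^1_{\rm D}$ be the displacement produced by $(f,\ell)$ without contact forces. Its trace belongs to $H^1(\Gamma_{\rm C})$: apply Lemma 2.3 to the load $\chi\ell$ and Proposition B.1 to $(f,(1-\chi)\ell)$. With a fixed linear extension operator, extend

$$
\big(c_1(g_{\rm n}-u^0_{\rm n}),\ c_2(u^0_\tau-g_\tau)\big)
$$

from $\Gamma_{\rm C}$ to a function $U^0$ on $\Sigma$ with $\|U^0\|_{W^{1,r}}\le C\|\mathsf d\|$.

Set $\mu=\mathcal Fc_1/c_2$. Through the relations $T=(-\sigma_{\rm n}/c_1,\sigma_\tau/c_2)$ and $u=u^0+\mathcal ST$, weak solutions to (CP) correspond exactly to pairs of measures $T=(p,q)\in H^{-1/2}$, supported in $\Gamma_{\rm C}$, such that

$$
\left\{\begin{array}{ll}
U=(h,s):=\mathcal MT+U^0&\text{on }\Sigma,\\
h\ge0\text{ a.e.},\quad p\ge0,\quad hp=0&\text{on }\Gamma_{\rm C},\\
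|q|\le\mu p,\quad sq+\mu|s|p=0&\text{on }\Gamma_{\rm C}.
\end{array}\right.\tag{2.5}
$$

### 2.3 Integrability of the contact stresses

The weight of Section 2.4 is defined only almost everywhere on $\Sigma$ and may be unbounded. We must therefore exclude singular pressures first.

**Lemma 2.4.** *Let $\nu\in H^{-1/2}(\Sigma)$ be a nonnegative measure supported in $\Gamma_{\rm C}$, let $\eta$ be a measure with $|\eta|\le\nu/8$, and let $\varphi\in L^r(\Sigma)$. Assume that $h\in H^{1/2}(\Sigma)$ satisfies*

$$
h'=-\mathcal H\nu-\eta+\varphi,\qquad h\ge0\ \text{ a.e. on }\Gamma_{\rm C},\qquad h=0\ \ \nu\text{-a.e.}
$$

*Then $\nu\in L^r(\Sigma)$ and $\|\nu\|_{L^r}\le C(\nu(\Sigma)+\|\varphi\|_{L^r})$.*

*Proof.* We work on one circle, where we may assume $\nu\ne0$. Let $S=\operatorname{supp}\nu$, let $\varphi^*$ be the uncentered maximal function of $\varphi$, and set

$$
V(x)=\frac1\pi\int\log\frac1{|e^{ix}-e^{iy}|}\,d\nu(y),\qquad
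\Phi(z)=\frac1{2\pi}\int\frac{e^{iy}+z}{e^{iy}-z}\,d\nu(y).
$$

Then $V'=-\mathcal H\nu$, and $\operatorname{Re}\Phi>0$ in the disc. On each arc of the complement of $S$, the function $V$ is convex and $\Phi=-iV'$.

*Step 1: a pointwise representative.* The measure $\nu$ has no atom, because Dirac masses are not in $H^{-1/2}$. So $h-V$, whose derivative is $\varphi-\eta$, is continuous. This gives a lower semicontinuous representative of $h$.

The Poisson means of $h$ converge to this representative at every point, by dominated convergence where $V$ is finite and by Fatou's lemma elsewhere. They also converge in $H^{1/2}$, hence in $L^1(\nu)$. Thus the representative vanishes $\nu$-a.e. By lower semicontinuity, $h\le0$ everywhere on $S$.

*Step 2: we show that*

$$
|\operatorname{Im}\Phi|\le\tfrac18\operatorname{Re}\Phi+\varphi^*\qquad\text{a.e. on }\Gamma_{\rm C}.\tag{2.6}
$$

Let $x\in\Gamma_{\rm C}\setminus S$ satisfy $h(x)\ge0$, and let $(x_1,x_2)$ be the component of the complement of $S$ containing $x$. Convexity and $h(x_1)\le0$ give

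$$
V'(x)\ge\frac{V(x)-V(x_1)}{x-x_1}\ge-\frac1{x-x_1}\int_{x_1}^x\varphi\ge-\varphi^*(x).
$$

Here $V(x_1+)=V(x_1)$ by dominated convergence, because $x_1$ is the nearest point of $S$ to the points just on its right. Using $x_2$ in the same way gives $V'(x)\le\varphi^*(x)$.

Next, almost every $x\in S$ is interior to $\Gamma_{\rm C}$, satisfies $h(x)=0$, and is such that the gradient of the harmonic extension of $h$ has a nontangential limit $\mathbf v$. Since $h\ge0$ a.e. near $x$, the Poisson formula gives $h(z)\ge-C_x(1-|z|)$ near $e^{ix}$. Differentiating along a ray with inward unit direction $\mathbf e$, we get $\mathbf v\cdot\mathbf e\ge-C_x|\mathbf e\cdot e^{ix}|$.

Letting $\mathbf e$ tend to each of the two tangent directions shows that the tangential component of $\mathbf v$ vanishes. For almost every $x$, that component equals $-\operatorname{Im}\Phi-\eta_{\rm ac}+\varphi$, and $|\eta_{\rm ac}|\le\nu_{\rm ac}/8=\operatorname{Re}\Phi/8$. This proves (2.6).

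*Step 3: a Hardy space bound.* Divide each arc of the complement of $\Gamma_{\rm C}$ into thirds. On such an arc, $\operatorname{Re}\Phi=0$ and $\operatorname{Im}\Phi$ is nonincreasing. On the middle third, $|\Phi|\le C\nu(\Sigma)$. Fix a smooth function $\vartheta$ with $|\vartheta|\le\pi/4$, equal to $\pi/4$ on the first thirds and to $-\pi/4$ on the last thirds.

Put $J=\varphi^*+\nu(\Sigma)$. These observations and (2.6) show that, at almost every point of the circle,

$$
|\Phi|\le CJ\qquad\text{or}\qquad|\arg\Phi-\vartheta|\le\vartheta_0:=\frac\pi4+\arcsin\frac14<\frac\pi3.
$$

For $N\ge1$, let $\Phi_N=(1/\Phi+1/N)^{-1}$. Then $|\Phi_N|\le\min(N,|\Phi|)$, and $\arg\Phi_N$ lies between $0$ and $\arg\Phi$. So $\Phi_N$ satisfies the same alternative.

Let $B$ be a bounded holomorphic function with $\operatorname{Im}B=\vartheta$ on the circle. Since $r\vartheta_0<\pi/2$,

$$
\operatorname{Re}\big(e^{-rB}\Phi_N^r\big)\ge c|\Phi_N|^r-CJ^r\qquad\text{a.e.}
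$$

The mean value property gives $\|\Phi_N\|_{L^r}^r\le C(\Phi(0)^r+\|J\|_{L^r}^r)$. The same bound holds on all smaller concentric circles, and there it passes to $\Phi$ as $N\to\infty$. Since $\operatorname{Re}\Phi$ is the Poisson integral of $\nu$, Proposition A.2 and the maximal inequality conclude the proof. ∎

**Proposition 2.5.** *If $\|\mu\|_\infty\le1/9$, then every solution to (2.5) belongs to $L^r$ and satisfies*

$$
\|T\|_{L^r}\le C\|U^0\|_{W^{1,r}}.\tag{2.7}
$$

*A solution exists if $\|\mu\|_\infty$ is below a positive constant depending only on the body.*

*Proof.* A solution satisfies $\langle T,U\rangle\le0$, so (2.4) gives $\|T\|_{H^{-1/2}}\le C\|U^0\|_{W^{1,r}}$. By (2.1), $h'=-\mathcal H\nu-\eta+\varphi$, with

$$
\nu=\frac{p-mq}\lambda,\qquad\eta=\frac{\beta q}\lambda,\qquad\|\varphi\|_{L^r}\le C\|U^0\|_{W^{1,r}}.
$$

Since $8p/9\le\lambda\nu\le10p/9$ and $|\eta|\le\nu/8$, Lemma 2.4 gives (2.7).

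For existence, fix $q\in L^r(\Gamma_{\rm C})$. Minimize $\frac12\langle T,\mathcal MT\rangle+\langle T,U^0\rangle$, where $T=(p,q)$, over the cone of nonnegative $p\in H^{-1/2}$ supported in $\Gamma_{\rm C}$. By (2.4) there is a unique minimizer $p[q]$. It is a Lipschitz function of $(q,U^0)\in H^{-1/2}\times H^{1/2}$ and vanishes when both vanish. Write $(h[q],s[q])=\mathcal M(p[q],q)+U^0$.

The optimality conditions are the second line of (2.5). Apply Lemma 2.4 with $\nu=p[q]/\lambda$ and $\eta=0$, placing the terms containing $q$ in $\varphi$. This yields

$$
\|p[q]\|_{L^r}\le C_1\big(\|q\|_{L^r}+\|U^0\|_{W^{1,r}}\big).
$$

If $2C_1\|\mu\|_\infty\le1$, the set-valued map

$$
q\longmapsto\big\{\hat q\ \big|\ |\hat q|\le\mu p[q],\ \ s[q]\hat q+\mu|s[q]|\,p[q]=0\big\}
$$

sends the closed ball of radius $\|U^0\|_{W^{1,r}}$ in $L^r(\Gamma_{\rm C})$ into itself, with nonempty convex values.

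Its graph is weakly closed. Indeed, if $q_j\rightharpoonup q$ in $L^r$, then $q_j\to q$ in $H^{-1/2}$. Hence $p[q_j]\rightharpoonup p[q]$ in $L^r$ and $s[q_j]\to s[q]$ in $L^3$, and both defining conditions pass to weak limits. Proposition B.2 provides a fixed point, which solves (2.5). ∎

### 2.4 A weighted energy inequality

From now on, $\kappa$ and $U=(h,s)$ are extended harmonically to $\mathbb D$. Thus $\kappa$ is smooth on $\overline{\mathbb D}$ and $\max|\kappa|<1$. We keep the notation $\kappa=m+i\beta$ and $\lambda=1-|\kappa|^2$.

Gradients are identified with complex numbers, and a dot denotes the real scalar product. In particular $(\kappa X_1)\cdot X_2=X_1\cdot(\bar\kappa X_2)$. Define

$$
P=\nabla h+\kappa\nabla s,\qquad Q=\nabla s+\bar\kappa\nabla h,
$$

$$
W(U)=P\cdot\nabla h+Q\cdot\nabla s,\qquad LU=(\operatorname{div}P,\operatorname{div}Q).
$$

We have $c|\nabla U|^2\le W(U)\le2|\nabla U|^2$. Since $U$ is harmonic, $LU$ is a linear expression in $\nabla U$ with smooth coefficients. The normal components of $P$ and $Q$ on $\Sigma$ are

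$$
\mathcal NU=\big(\Lambda h+(m+\beta\mathcal H)\Lambda s,\ \ \Lambda s+(m-\beta\mathcal H)\Lambda h\big).
$$

Modulo smoothing operators, $\mathcal H$ commutes with smooth functions and $\mathcal H^2=-\mathrm I$. Therefore $\mathcal N\mathcal G-\mathrm I$ is smoothing, and

$$
\mathcal B:=\mathcal N\mathcal M-\mathrm I\quad\text{is bounded from }H^{-1}(\Sigma)\text{ to }L^2(\Sigma).\tag{2.8}
$$

Set $b=2/(1+\delta)\in[\frac85,2)$ and $\|U\|_*=\|U\|_{W^{1,b}(\mathbb D)}$. The Sobolev and trace theorems give

$$
\|U\|_{L^8(\mathbb D)}+\|U\|_{L^4(\Sigma)}+\|U\|_{H^{1/2-\delta}(\Sigma)}\le C\|U\|_*,\qquad
\|U\|_{L^4(\mathbb D)}\le C\|U\|_{L^2(\Sigma)}.\tag{2.9}
$$

The last bound holds because harmonic extension maps $L^2(\Sigma)$ to $H^{1/2}(\mathbb D)$.

Let $0<\varepsilon\le\min(\delta,1/24)$. No constant below depends on $\varepsilon$. Given a harmonic function $\alpha$ on $\mathbb D$ with $|\alpha|\le\varepsilon$, let $\tilde\alpha$ be its conjugate vanishing at the centers, so that $\nabla\tilde\alpha=i\nabla\alpha$. We associate with $\alpha$ the functions

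$$
\rho=e^{\beta\tilde\alpha},\qquad\psi=\rho\,\frac{\sin(\beta\alpha)}\beta,\qquad w=\rho\cos(\beta\alpha)-m\psi,\qquad Y=\rho\,e^{i\beta\alpha}\nabla\alpha,
$$

where $\sin(\beta\alpha)/\beta$ means $\alpha$ if $\beta=0$. We also put $\omega=1+|\tilde\alpha|/\varepsilon$.

**Lemma 2.6 (Properties of the weights).** *One has $|\psi|\le\varepsilon\rho$, $|w-\rho|\le2\varepsilon\rho$, and*

$$
\|\rho^{-1}\|_{L^{1/\delta}(\mathbb D)}\le C,\qquad|\log\rho(z)|\le\frac{C\varepsilon}{1-|z|}.\tag{2.10}
$$

*Both on $\mathbb D$ and on $\Sigma$,*

$$
\|\rho\omega^2\|_{L^{12}}\le C,\qquad\|w-1\|_{L^{12}}+\|\psi\|_{L^{12}}\le C\varepsilon.\tag{2.11}
$$

*Finally, in $\mathbb D$,*

$$
|\nabla\psi-Y|+|\nabla w+\bar\kappa Y|\le C\varepsilon\rho\omega,\qquad
|\operatorname{div}(\lambda Y)|+|\nabla\rho\cdot\nabla\alpha|\le C\rho\omega|\nabla\alpha|.\tag{2.12}
$$

*Proof.* The first two bounds follow from $|\kappa|<1$. By Proposition A.3, $e^\omega$ has uniformly bounded integrals on the concentric circles, including $\Sigma$. Also $\rho^{\pm1}\le e^{\varepsilon\omega}$, $|\rho-1|\le\varepsilon\omega e^{\varepsilon\omega}$ and $|\nabla\tilde\alpha|\le C\varepsilon/(1-|z|)$. These facts give (2.10) and (2.11).

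If $m$ and $\beta$ are held constant, differentiation gives

$$
\nabla\psi=Y,\qquad\nabla(\rho\cos(\beta\alpha))=i\beta Y,\qquad\nabla w=-\bar\kappa Y,\qquad\nabla\rho\cdot\nabla\alpha=0.
$$

In that case $\psi$ is harmonic, because $\rho e^{-i\beta\alpha}=e^{-i\beta(\alpha+i\tilde\alpha)}$ is holomorphic. So $\operatorname{div}Y=0$ as well.

In general, the left-hand sides of (2.12) thus contain only the terms in which a derivative falls on $m$, $\beta$ or $\lambda$. These are bounded by means of

$$
|\partial_\beta\rho|+|\partial_\beta\psi|+|\partial_\beta w|+|\partial_mw|\le C\varepsilon\rho\omega,\qquad\partial_\beta Y=(\tilde\alpha+i\alpha)Y.\qquad∎
$$

Fix a smooth odd nondecreasing function $\gamma:\mathbb R\to[-1,1]$ with $\gamma=1$ on $[1,\infty)$. Call $U=(h,s)$ *regular* if, on each circle, $h$ and $s$ are trigonometric polynomials without common zero and $h\not\equiv0$. For such $U$, let $\alpha$ be the bounded harmonic function with boundary values

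$$
\alpha=\varepsilon\gamma(s/h)\qquad\text{a.e. on }\Sigma,
$$

and define the test field

$$
Z=(Z_1,Z_2)=(wh+\psi s,\ ws).\tag{2.13}
$$

Almost everywhere on $\Sigma$, we have

$$
\operatorname{sgn}(h)\,Z_1=w|h|+|\psi||s|\ge\frac\varepsilon2\,w|s|.\tag{2.14}
$$

The equality holds because $\psi hs\ge0$. The inequality is clear if $|h|\ge|s|$. Otherwise $|\alpha|=\varepsilon$, and then $|\psi|\ge\rho\sin\varepsilon\ge\varepsilon w/2$.

**Lemma 2.7 (Weighted coercivity).** *Every regular $U$ satisfies*

$$
\int_\Sigma\mathcal NU\cdot Z\ge(1-C\varepsilon)\int_{\mathbb D}\rho W(U)+\int_{\mathbb D}U\cdot LU-C\varepsilon\|U\|_*^2.
$$

*Proof.* Put $\Upsilon=|\nabla U|+\omega|U|$ and $\mathcal E=\int_{\mathbb D}\rho W(U)+\|U\|_*^2$. By (2.9) and (2.11),

$$
\int_{\mathbb D}\rho\Upsilon^2\le C\mathcal E.\tag{2.15}
$$

We first justify the three integrations by parts made below. On $\Sigma$, the function $\alpha$ is smooth except at the finitely many zeros $z_j$ of $h$, and it equals $\pm\varepsilon$ on each side of them. Thus $\alpha$ is a smooth function plus multiples of $\arg(1-z/z_j)$, with coefficients at most $2\varepsilon/\pi$ in modulus.

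Let $d$ be the distance to these zeros. With constants depending on $U$ and $\varepsilon$, we have $h=O(d)$, $|\nabla\alpha|=O(d^{-1})$ and $\rho\omega^2=O(d^{-\varepsilon})$. Each vector field to which we apply the divergence theorem is locally Lipschitz away from the $z_j$, is $O(d^{-\varepsilon})$, and has divergence $O(d^{-1-\varepsilon})$. So all integrals converge absolutely, and small arcs around the $z_j$ contribute nothing in the limit. In the rest of the proof, all constants are independent of $U$ and $\varepsilon$.

*Step 1: a Caccioppoli inequality.* In $\overline{\mathbb D}$, let $k=h\gamma(s/h)$, with $k=0$ where $h=0$. This is a Lipschitz function of $(h,s)$, and we have $|k|\le|h|$ and $|\nabla k|\le C|\nabla U|$.

The field $\rho h(h\alpha-\varepsilon k)\nabla\alpha$ vanishes on $\Sigma$. Its divergence is

$$
\rho h^2|\nabla\alpha|^2+\rho\big(2\alpha h\nabla h-\varepsilon k\nabla h-\varepsilon h\nabla k\big)\cdot\nabla\alpha+h(h\alpha-\varepsilon k)\nabla\rho\cdot\nabla\alpha.
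$$

Integrating and using (2.12), we obtain

$$
\int_{\mathbb D}\rho h^2|\nabla\alpha|^2\le C\varepsilon\int_{\mathbb D}\rho|h||\nabla\alpha|\Upsilon.
$$

By Cauchy–Schwarz and (2.15), the left-hand side is at most $C\varepsilon^2\mathcal E$. Hence

$$
\int_{\mathbb D}\rho|h||\nabla\alpha|\Upsilon\le C\varepsilon\mathcal E.\tag{2.16}
$$

We write $\simeq$ between functions whose difference is bounded in modulus by $C(\varepsilon\rho\Upsilon^2+\rho|h||\nabla\alpha|\Upsilon)$. By (2.15) and (2.16), their integrals differ by at most $C\varepsilon\mathcal E$.

*Step 2: the cancellation.* Differentiating (2.13) gives

$$
\begin{aligned}
P\cdot\nabla Z_1+Q\cdot\nabla Z_2={}&wW(U)+\psi P\cdot\nabla s+hP\cdot\nabla w\\
&+s\nabla h\cdot(\nabla\psi+\kappa\nabla w)+s\nabla s\cdot(\nabla w+\bar\kappa\nabla\psi).
\end{aligned}
$$

By Lemma 2.6, the first line on the right is $\simeq\rho W(U)$. By (2.12), up to errors bounded by $C\varepsilon\rho\omega$, the vector $\nabla\psi+\kappa\nabla w$ equals $\lambda Y$ and the vector $\nabla w+\bar\kappa\nabla\psi$ vanishes. Therefore

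$$
P\cdot\nabla Z_1+Q\cdot\nabla Z_2\simeq\rho W(U)+\lambda s\nabla h\cdot Y.\tag{2.17}
$$

*Step 3: the sign of the remaining term.* Choose $\gamma_0\in C_c^\infty((-1,1),[0,1])$ equal to $1$ on $[-\frac12,\frac12]$. Put $\Xi=hs\,\gamma_0(h/s)$, with $\Xi=0$ where $s=0$. This is a $C^1$ function of $(h,s)$, homogeneous of degree two. It satisfies

$$
|\Xi|\le|h||U|,\qquad|s\nabla h-\nabla\Xi|\le C|h||\nabla U|.
$$

Indeed, the last difference is $-h\nabla s$ where $|h|<|s|/2$, and $|U|\le3|h|$ elsewhere. Together with (2.12), these bounds give

$$
\lambda s\nabla h\cdot Y\simeq\operatorname{div}(\lambda\Xi Y).
$$

At a point of $\Sigma$ where $\Xi\ne0$, we have $0<|h|<|s|$. So $\alpha=\varepsilon\operatorname{sgn}\Xi$ on a boundary arc around that point. This value is a global maximum of $\alpha$ if $\Xi>0$, and a global minimum if $\Xi<0$. Hence $\nabla\alpha$ is parallel there to the outward normal $\mathbf n$ of $\mathbb D$, and

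$$
\Xi\,Y\cdot\mathbf n=\rho\cos(\beta\alpha)\,\Xi\,\partial_{\mathbf n}\alpha\ge0.
$$

Thus $\int_{\mathbb D}\operatorname{div}(\lambda\Xi Y)\ge0$, and (2.17) yields

$$
\int_{\mathbb D}\big(P\cdot\nabla Z_1+Q\cdot\nabla Z_2\big)\ge\int_{\mathbb D}\rho W(U)-C\varepsilon\mathcal E.
$$

*Step 4: conclusion.* The divergence theorem, applied to $Z_1P+Z_2Q$, gives

$$
\int_\Sigma\mathcal NU\cdot Z=\int_{\mathbb D}\big(P\cdot\nabla Z_1+Q\cdot\nabla Z_2+Z\cdot LU\big).
$$

By (2.9), (2.11) and Hölder's inequality with exponents $4$, $8$ and $8/5$, we have $\int_{\mathbb D}|Z-U||LU|\le C\varepsilon\|U\|_*^2$. The lemma follows. ∎

**Proposition 2.8 (Weighted energy inequality).** *There is $\varepsilon_0>0$ such that the following holds for $0<\varepsilon\le\varepsilon_0$. Let $U=(h,s)\in W^{1,r}(\Sigma,\mathbb R^2)$ and $T=(p,q)\in L^r(\Sigma,\mathbb R^2)$ satisfy*

$$
ph\le0,\qquad qs\le\frac\varepsilon2|p||s|\qquad\text{a.e. on }\Sigma,\tag{2.18}
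$$

*and put $F=\mathcal NU-T$. Then there is a harmonic function $\alpha$, with $|\alpha|\le\varepsilon$, whose weight $\rho$ satisfies*

$$
(1-C\varepsilon)\int_{\mathbb D}\rho W(U)+\int_{\mathbb D}U\cdot LU\le\int_\Sigma F\cdot U+C\varepsilon\|U\|_*\big(\|U\|_*+\|F\|_{L^r}\big).\tag{2.19}
$$

*Proof.* Choose $\varepsilon_0\le\min(\delta,1/24)$ so that $C\varepsilon_0\le1/2$. Since $ph\le0$, there is a measurable function $\varsigma:\Sigma\to\{-1,1\}$ with $h=\varsigma|h|$ and $p=-\varsigma|p|$.

We construct regular $U_j=(h_j,s_j)$ converging to $U$ in $W^{1,r}$, such that $\varsigma h_j>0$ outside a set $O_j$ of measure at most $2/j$. Take a smooth $\phi$ with $|\{\varsigma\phi\le0\}|<1/j$. For every $t>0$, we have $\varsigma(h+t\phi)>0$ wherever $\varsigma\phi>0$. Choose $t$ with $t\|\phi\|_{W^{1,r}}<1/j$. Convergence in $W^{1,r}$ is uniform, so any trigonometric polynomial $h_j$ close enough to $h+t\phi$ is suitable. Finally, approximate $s$ by a trigonometric polynomial and add a small constant so that it does not vanish at the zeros of $h_j$.

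Let $\alpha_j,\rho_j,w_j,Z_j$ be associated with $U_j$. Outside $O_j$ we have $p=-\operatorname{sgn}(h_j)|p|$. There, (2.14) and (2.18) give

$$
T\cdot Z_j\le w_j\Big(qs_j-\frac\varepsilon2|p||s_j|\Big)\le2w_j|T|\,\|s_j-s\|_\infty.
$$

By (2.11), $w_j$ and $Z_j$ are bounded in $L^3(\Sigma)$. Since $\|T\|_{L^r(O_j)}\to0$, it follows that

$$
\limsup_{j\to\infty}\int_\Sigma T\cdot Z_j\le0.
$$

Moreover, $F_j:=\mathcal NU_j-T$ tends to $F$ in $L^r$. Hölder's inequality with exponents $3/2$, $4$ and $12$ gives

$$
\int_\Sigma F_j\cdot Z_j\le\int_\Sigma F_j\cdot U_j+C\varepsilon\|F_j\|_{L^r}\|U_j\|_*.
$$

Insert these bounds in Lemma 2.7. We have $U_j\to U$ in $H^1(\mathbb D)$. Along a subsequence, $\alpha_j$ converges locally uniformly to a harmonic $\alpha$ with $|\alpha|\le\varepsilon$, and then $\rho_j\to\rho$ locally uniformly. Fatou's lemma gives (2.19). ∎

### 2.5 Uniqueness and stability

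**Proposition 2.9.** *There is $\varepsilon_1>0$ with the following property. Let $T\in L^r(\Sigma,\mathbb R^2)$ be supported in $\Gamma_{\rm C}$, let $U^0\in W^{1,r}(\Sigma,\mathbb R^2)$, and put $U=\mathcal MT+U^0$. If (2.18) holds with $\varepsilon=\varepsilon_1$, then*

$$
\|T\|_{H^{-1/2-\delta}}\le C\|U^0\|_{W^{1,r}}.
$$

*Proof. Step 1: an estimate with a compact remainder.* Assume (2.18) for some $\varepsilon\le\varepsilon_0$. By (2.8), $F=\mathcal BT+\mathcal NU^0$, and so

$$
\|U\|_{L^2(\Sigma)}+\|F\|_{L^r}\le C\big(\|T\|_{H^{-1}}+\|U^0\|_{W^{1,r}}\big).
$$

Hölder's inequality and (2.9) give

$$
\|\nabla U\|_{L^b}^2\le\|\rho^{-1}\|_{L^{1/\delta}}\int_{\mathbb D}\rho|\nabla U|^2,\qquad
\Big|\int_{\mathbb D}U\cdot LU\Big|\le C\|U\|_{L^2(\Sigma)}\|U\|_*.
$$

Hence (2.10) and (2.19) imply

$$
\|U\|_*^2\le C\big(\|U\|_{L^2(\Sigma)}+\|F\|_{L^r}\big)\|U\|_*+C\varepsilon\|U\|_*^2.
$$

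For small $\varepsilon$ the last term is absorbed. Using $T=\mathcal NU-F$ and (2.9), we conclude that

$$
\|U\|_*+\|T\|_{H^{-1/2-\delta}}\le C\big(\|T\|_{H^{-1}}+\|U^0\|_{W^{1,r}}\big).\tag{2.20}
$$

*Step 2: removal of the remainder.* It suffices to show that $\|T\|_{H^{-1}}\le C\|U^0\|_{W^{1,r}}$ when $\varepsilon$ is small enough. If this fails, there are $T_j$, $U_j^0$ and $U_j$ as in the statement, satisfying (2.18) with $\varepsilon=1/j$, such that

$$
\|T_j\|_{H^{-1}}=1,\qquad\|U_j^0\|_{W^{1,r}}\to0.
$$

By (2.20) and compactness, a subsequence of $T_j$ converges in $H^{-1}$ to some $T$ of norm one, supported in $\Gamma_{\rm C}$. Then $F_j\to F:=\mathcal BT$ in $L^r$, and $U_j\to U:=\mathcal MT$ in $L^2(\Sigma)$. The convergence of $U_j$ also holds in $L^4(\mathbb D)$, in $C^1_{\rm loc}(\mathbb D)$, weakly in $W^{1,b}(\mathbb D)$ and weakly in $L^4(\Sigma)$.

By (2.10), the weights given by Proposition 2.8 tend to $1$ locally uniformly. Fatou's lemma in (2.19) gives

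$$
\int_{\mathbb D}\big(W(U)+U\cdot LU\big)\le\int_\Sigma F\cdot U.
$$

In particular $U\in H^1(\mathbb D)$, so $T=\mathcal NU-F$ belongs to $H^{-1/2}$. By Green's formula, the left-hand side equals $\langle\mathcal NU,U\rangle$. Thus $\langle T,\mathcal MT\rangle\le0$, and (2.4) forces $T=0$. This is a contradiction. ∎

**Theorem 2.10 (Uniqueness and stability).** *Assume (A1)–(A3) and let $\delta\in(0,\frac14]$. There are $\mathcal F_\delta>0$ and $C>0$, depending only on the body and on $\delta$, such that the following holds.*

*If $\|\mathcal F\|_\infty\le\mathcal F_\delta$, then (CP) has exactly one weak solution for every $\mathsf d\in\mathcal D$, and*

$$
\|\sigma_{\rm n}\|_{L^{3/2}(\Gamma_{\rm C})}+\|\sigma_\tau\|_{L^{3/2}(\Gamma_{\rm C})}\le C\|\mathsf d\|.
$$

*Let $u_1,u_2$ be the solutions for two such pairs $(\mathsf d_1,\mathcal F_1)$ and $(\mathsf d_2,\mathcal F_2)$, and put*

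$$
\Delta=\|\mathsf d_1-\mathsf d_2\|+\|\mathcal F_1-\mathcal F_2\|_\infty\|\mathsf d_2\|.
$$

*Then*

$$
\|u_1-u_2\|_{H^{1-\delta}(\Omega)}\le C\Delta,\qquad
\|u_1-u_2\|_{H^1(\Omega)}\le C\Delta^{\frac1{1+3\delta}}\big(\|\mathsf d_1\|+\|\mathsf d_2\|\big)^{\frac{3\delta}{1+3\delta}}.
$$

*Proof.* Choose $\mathcal F_\delta$ so that $\|\mu\|_\infty\le\varepsilon_1/2$ and both parts of Proposition 2.5 apply. This gives existence, and the stress bound for every weak solution.

Let $T_1,T_2$ solve (2.5) with the same $\mu$ and with data $U_1^0,U_2^0$. They belong to $L^r$, so the contact conditions hold almost everywhere. On $\Gamma_{\rm C}$,

$$
(p_1-p_2)(h_1-h_2)=-p_1h_2-p_2h_1\le0,
$$

$$
(q_1-q_2)(s_1-s_2)\le-\mu(p_1-p_2)(|s_1|-|s_2|)\le\mu|p_1-p_2||s_1-s_2|.
$$

Outside $\Gamma_{\rm C}$, both $T_1$ and $T_2$ vanish. So Proposition 2.9 applies to the differences, and

$$
\|T_1-T_2\|_{H^{-1/2-\delta}}\le C\|U_1^0-U_2^0\|_{W^{1,r}}.\tag{2.21}
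$$

This proves uniqueness.

Now let the coefficients $\mu_1,\mu_2$ differ. Write $q_2=\mu_2p_2\zeta$, with $|\zeta|\le1$ and $\zeta s_2=-|s_2|$, and put $\hat T_2=(p_2,\mu_1p_2\zeta)$. Then $\hat T_2$ solves (2.5), with the same $U_2$, for the coefficient $\mu_1$ and the datum $U_2^0+\mathcal M(T_2-\hat T_2)$. By (2.7),

$$
\|T_2-\hat T_2\|_{L^r}\le C\|\mathcal F_1-\mathcal F_2\|_\infty\|\mathsf d_2\|.
$$

Thus (2.21) gives $\|T_1-T_2\|_{H^{-1/2-\delta}}\le C\Delta$. Since $L^r\subset H^{-1/6}$, we also have $\|T_1-T_2\|_{H^{-1/6}}\le C(\|\mathsf d_1\|+\|\mathsf d_2\|)$. Interpolation between these two bounds controls the $H^{-1/2}$ norm, with the stated exponents. Both estimates now follow from $u_j=u_j^0+\mathcal ST_j$ and (2.2). ∎

### 2.6 Dependence on the shape

In this subsection, $\mathrm A$, $\ell$, $g$ and $\mathcal F$ are smooth on $\mathbb R^2$, (A2) holds on $\mathbb R^2$, and $f\in H^1(\mathbb R^2,\mathbb R^2)$. Let $\mathcal P$ be a compact convex set with nonempty interior in a finite-dimensional subspace of $C_c^\infty(\mathbb R^2,\mathbb R^2)$. Assume that each $\theta\in\mathcal P$ has Lipschitz constant less than $1$.

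We consider (CP) on $\Omega_\theta=(\mathrm{id}+\theta)(\Omega)$, the three parts of the boundary being transported by $\mathrm{id}+\theta$.

**Theorem 2.11 (Shape stability).** *The threshold $\mathcal F_\delta$ can be chosen independently of $\theta\in\mathcal P$. If $\|\mathcal F\|_\infty\le\mathcal F_\delta$ and $u_\theta$ is the solution on $\Omega_\theta$, then the map*

$$
\theta\in\mathcal P\longmapsto\overline u_\theta:=u_\theta\circ(\mathrm{id}+\theta)
$$

*is Lipschitz into $H^{1-\delta}(\Omega,\mathbb R^2)$, and Hölder continuous with exponent $1/(1+3\delta)$ into $H^1(\Omega,\mathbb R^2)$.*

*Proof.* Pull the problem back to $\Omega$, and keep $\Sigma$, the coordinates and the cut-offs fixed. The forms $a_\theta$ are Lipschitz in $\theta$. They are uniformly coercive, since each is coercive and $\mathcal P$ is compact.

In the proof of Lemma 2.3, the functions $a^{jl}$, $E$, $R$, $c_1$, $c_2$ and $\kappa$ now depend smoothly on $\theta$. By (2.3), the field $u^\sharp$, its body force and its traction error are Lipschitz in $\theta$ in $H^1$, $L^2$ and $H^{1/2}$ respectively, with constant $C\|T\|_{H^{-1/2}}$.

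Subtract the equations satisfied by $\mathcal S_\theta T-u_\theta^\sharp$ at two parameters $\theta_1,\theta_2$. The resulting right-hand side is bounded by $C|\theta_1-\theta_2|\|T\|_{H^{-1/2}}$ in the dual of $H^1_{\rm D}$, and in $L^2\times H^{1/2}$ near $\operatorname{supp}\chi$. Proposition B.1, followed by the duality and interpolation of Lemma 2.3, shows that $\mathcal K_\theta$ is Lipschitz in $\mathcal L(H^{-1},H^1)$.

Consequently $\mathcal M_\theta$ is Lipschitz in $\mathcal L(L^r,W^{1,r})$, and $\mathcal M_\theta,\mathcal B_\theta$ are Lipschitz in $\mathcal L(H^{-1},L^2)$. The pulled-back data are Lipschitz in $\mathcal D$, so the same argument shows that $U_\theta^0$ is Lipschitz in $W^{1,r}$.

The constants in Propositions 2.5 and 2.8 and in (2.20) are therefore uniform in $\theta$. In Step 2 of Proposition 2.9, let $\theta_j$ vary with $j$ and extract a convergent subsequence. Then $\kappa_{\theta_j}$ converges in $C^1(\overline{\mathbb D})$, and $\mathcal M_{\theta_j},\mathcal B_{\theta_j}$ converge in $\mathcal L(H^{-1},L^2)$. Every passage to the limit remains valid, and (2.4) for the limiting body gives the contradiction. Thus $\mathcal F_\delta$ and the constant in (2.21) are uniform.

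Finally, $T_{\theta_2}$ solves (2.5) for the operator $\mathcal M_{\theta_1}$, the coefficient $\mu_{\theta_2}$ and the datum

$$
U^0_{\theta_2}+(\mathcal M_{\theta_2}-\mathcal M_{\theta_1})T_{\theta_2}.
$$

By (2.7) and the proof of Theorem 2.10, the map $\theta\mapsto T_\theta$ is bounded in $L^r$, Lipschitz in $H^{-1/2-\delta}$, and Hölder continuous in $H^{-1/2}$ with exponent $1/(1+3\delta)$. We conclude from (2.2) and $\overline u_\theta=u_\theta^0+\mathcal S_\theta T_\theta$, since $u_\theta^0\in H^1_{\rm D}$ and $\mathcal S_\theta\in\mathcal L(H^{-1/2},H^1_{\rm D})$ are Lipschitz in $\theta$. ∎

**Corollary 2.12 (Material derivative).** *In the setting of Theorem 2.11, the map*

$$
\theta\longmapsto(\overline u_\theta,U_\theta,T_\theta)\in H^{1-\delta}(\Omega)\times L^2(\Sigma)\times H^{-1/2-\delta}(\Sigma)
$$

*is Fréchet differentiable at almost every $\theta\in\mathcal P$. For almost every $\theta$, its derivative in any direction, denoted by a dot, satisfies*

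$$
\left\{\begin{array}{ll}
\dot h=0&\text{a.e. on }\{h=0\},\\
\dot s=0&\text{a.e. on }\{s=0\},\\
\dot p=\dot q=0&\text{as distributions on }\{h>0\},\\
\dot q=\mp(\mu\dot p+\dot\mu p)&\text{as distributions on }\{\pm s>0\}.
\end{array}\right.
$$

*The compliance $\mathcal J(\theta)=\int_{\Omega_\theta}f\cdot u_\theta+\int_{(\mathrm{id}+\theta)(\Gamma_{\rm N})}\ell\cdot u_\theta$ is Lipschitz on $\mathcal P$. In particular it has a minimizer, and a shape gradient almost everywhere.*

*Proof.* The map is Lipschitz from a finite-dimensional set into a Hilbert space, so Rademacher's theorem applies. The assertion on $\mathcal J$ follows by a change of variables and the trace theorem.

The map $\theta\mapsto U_\theta$ belongs to $H^1(\operatorname{int}\mathcal P,L^2(\Sigma))=L^2(\Sigma,H^1(\operatorname{int}\mathcal P))$. The gradient of a Sobolev function vanishes a.e. on its zero set, so Fubini's theorem gives the first two conditions.

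This map is also bounded in $W^{1,r}$, hence continuous into $C^0(\Sigma)$. On a compact subset of $\{h>0\}$, the relation $p=q=0$ therefore holds for all nearby parameters. The same is true of $q=\mp\mu p$ on a compact subset of $\{\pm s>0\}$. Differentiating these relations gives the last two conditions. ∎

**Remark 2.13.** We do not prove that directional material derivatives exist at every shape, nor that Lipschitz continuity holds with $\delta=0$.

## A Reminders on harmonic analysis on the circle

The conjugation operator $\mathcal H$ and the operators $\Lambda$ and $\Lambda^{-1}$ multiply the Fourier coefficient of index $\xi\ne0$ by $-i\operatorname{sgn}\xi$, $|\xi|$ and $|\xi|^{-1}$ respectively. All three annihilate constants. Thus $\Lambda v=\mathcal Hv'$ is the outward normal derivative of the harmonic extension of $v$, and $(\Lambda^{-1}v)'=-\mathcal Hv$.

An operator has *order $-2$* if it maps $H^t$ to $H^{t+2}$ for all $t$. It is *smoothing* if it maps every Sobolev space into every other one. A computation on Fourier coefficients shows that the commutator of a smooth function with $\mathcal H$ is smoothing, and that its commutator with $\Lambda^{-1}$ has order $-2$. The next three results are in [11, Chapters I–III].

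**Proposition A.1 (M. Riesz, Hardy–Littlewood).** *The operator $\mathcal H$ and the uncentered maximal operator are bounded on $L^t$ for $1<t<\infty$.*

**Proposition A.2 (Boundary values).** *The Poisson integral and the conjugate Poisson integral of a finite measure $\nu$ have finite nontangential limits almost everywhere. The first limit is the density $\nu_{\rm ac}$ of the absolutely continuous part of $\nu$. If the Poisson integral is uniformly bounded in $L^t(dx)$ on concentric circles for some $t>1$, then $\nu\in L^t$, with the same bound.*

**Proposition A.3 (Zygmund).** *Let $\alpha$ be harmonic in the unit disc with $|\alpha|\le\varepsilon$, and let $\tilde\alpha$ be its conjugate with $\tilde\alpha(0)=0$. On each concentric circle, including the unit circle, the mean of $e^{|\tilde\alpha|/\varepsilon}$ is at most $2/\cos1$.*

## B Reminders on elliptic regularity and fixed points

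**Proposition B.1 (Local regularity, see [17, Chapter 4]).** *Assume (A1)–(A3). Let $O_1\Subset O_2$ be open subsets of $\mathbb R^2$, such that $\overline{O_2}\cap\Gamma\subset\Gamma_0$ and $\mathrm A$ is smooth on $\overline{O_2\cap\Omega}$. Let $v\in H^1(O_2\cap\Omega,\mathbb R^2)$ solve $-\operatorname{div}(\mathrm{Ae}(v))=f$ in $O_2\cap\Omega$ and $\mathrm{Ae}(v)\mathrm n=\ell$ on $O_2\cap\Gamma$, in the weak sense. Then*

$$
\|v\|_{H^2(O_1\cap\Omega)}\le C\big(\|v\|_{H^1(O_2\cap\Omega)}+\|f\|_{L^2(O_2\cap\Omega)}+\|\ell\|_{H^{1/2}(O_2\cap\Gamma)}\big).
$$

*The constant is uniform over compact families of smooth coefficients and smooth changes of variables.*

**Proposition B.2 (Kakutani–Fan–Glicksberg, see [12]).** *A set-valued map from a nonempty compact convex subset of a Hausdorff locally convex space into itself has a fixed point if its graph is closed and its values are nonempty and convex.*
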